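\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hb}{\overline{\mathbb H}}
\newcommand{\LL}{\mathbb L}
\newcommand{\wt}{\widetilde}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par}

\begin{document}

\title{Universality and Self-Similarity of the Zakeri Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

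\begin{abstract}
For a rotation number of bounded type, the Zakeri curve consists of the cubic polynomials with both critical points on the boundary of a fixed Siegel disk. We prove that this curve is universal. In every one-parameter family of rational maps in which two critical points compete for such a boundary, the transition locus is, on a dense open subset, a $C^{1+\varepsilon}$-conformal copy of the Zakeri curve. We also prove that the local geometry of the curve depends only on the tail of the continued fraction. For quadratic irrational rotation numbers, the curve is asymptotically self-similar at a dense set of points, with universal scaling factors.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The boundary of a quadratic Siegel disk of bounded type has a rigid small-scale geometry. McMullen showed that this geometry is shared by all quadratic-like maps with the same rotation number, and that it is self-similar when the rotation number is a quadratic irrational \cite{McM98}. When two critical points compete for the boundary, a second curve appears, this time in the parameter plane. We show that it has the same two properties.

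Let $\theta$ be an irrational number of bounded type, and let $\lambda=e^{2\pi i\theta}$. Consider a holomorphic family $f_p$ of rational maps of a fixed degree at least two, parametrized by a plane domain, with $f_p(0)=0$ and $f_p'(0)=\lambda$. Write $\Delta_p$ for the Siegel disk at $0$. We call the family \emph{bicritical} if two of its critical points, counted with multiplicity, are holomorphic functions $c_1(p),c_2(p)$, and the remaining ones stay off $\partial\Delta_p$. Nothing is assumed about the orbits of the remaining critical points. Any family with marked critical points is bicritical near a parameter with exactly two critical points on the Siegel boundary. Put
\[
 Z=\{p:c_1(p),c_2(p)\in\partial\Delta_p\}.
\]
For $p\in Z$, the \emph{critical angle} $\alpha(p)\in\R/\Z$ is the angle from $c_1(p)$ to $c_2(p)$ in the linearizing coordinate.

The basic example is the cubic family
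\[
 P_c(z)=\lambda z\Bigl(1-\frac{1+c^{-1}}2z+\frac{z^2}{3c}\Bigr),\qquad c_1=1,\quad c_2=c.
\]
Its locus $Z$ is the \emph{Zakeri curve} $\Gamma_\theta$. It is a Jordan curve on which $\alpha$ is a homeomorphism; see \cite[Theorem 14.3]{Zak99} and \cite[Lemma 3.2]{FS26}. We denote the inverse of $\alpha$ by $\gamma_\theta$ and regard it as a periodic function on $\R$.

Ch\'eritat identified $\Gamma_\theta$ with the support of the Laplacian of the logarithm of the conformal radius \cite{Che20}. Fu and Su recently proved that $\Gamma_\theta$ is a quasicircle and that $\gamma_\theta$ is quasisymmetric \cite{FS26}. Their theorem is the starting point of this paper. Jordan curves of the same kind have been found for quadratic rational maps \cite{Zha08,FYZ22} and for cubic polynomials with a cycle of two Siegel disks \cite{FHM24}. Polynomials with all critical points on the Siegel boundary are also central to the recent proof that the Brjuno condition is optimal for polynomials \cite{BCR26,DLZ26}.

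These results treat one family at a time. The model for a comparison between families is the universality of the Mandelbrot set, whose quasiconformal copies are dense in every bifurcation locus \cite{DH85,McM00}. All quasicircles are quasiconformally equivalent, so a finer equivalence is needed here. A map $\Xi:X\to Y$ between plane sets is a \emph{$C^{1+}$-conformal equivalence at $p$} if it agrees near $p$ with a $C^{1+\varepsilon}$ diffeomorphism $\chi:O\to O'$ between open sets, for some $\varepsilon>0$, such that $\chi(X\cap O)=Y\cap O'$ and $\bar\partial\chi=0$ on $X\cap O$. Such a map preserves local dimensions, and it preserves rescaling limits up to similarity.

\begin{theorem}[Universality]\label{thm:universal}
In a bicritical family, call $p\in Z$ regular if $\gamma_\theta\circ\alpha:Z\to\Gamma_\theta$ is a $C^{1+}$-conformal equivalence at $p$.
\begin{enumerate}[label=\textup{(\alph*)}]
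\item The regular points form a dense open subset of $\partial Z$.
\item A point $p$ is regular if and only if $Z$ is, near $p$, an open Jordan arc on which $\alpha$ is injective.
\end{enumerate}
\end{theorem}

Exceptional points can occur: after the substitution $c=c_0+p^2$ with $c_0\in\Gamma_\theta$, four arcs of $Z$ meet at $p=0$. The next theorem compares different parts of one curve, and curves with different rotation numbers. Let $\Lambda_\theta=\Z+\theta\Z$, and suppose that
\begin{equation}\label{eq:modular}
 \wt\theta=\frac{k_1\theta+k_2}{k_3\theta+k_4},\qquad
 \begin{pmatrix}k_1&k_2\\k_3&k_4\end{pmatrix}\in SL_2(\Z),\qquad
 a=\frac1{k_3\theta+k_4}>0,\qquad b\in\Lambda_{\wt\theta}.
\end{equation}

\begin{theorem}[Modular invariance]\label{thm:modular}
For every real $x_0$ outside a locally finite subset of $\Lambda_\theta$, the map $\gamma_\theta(x)\mapsto\gamma_{\wt\theta}(ax+b)$, defined for $x$ near $x_0$, is a $C^{1+}$-conformal equivalence at $\gamma_\theta(x_0)$. In particular, all subarcs of $\Gamma_\theta$ have the same Hausdorff dimension, and this dimension depends only on the tail of the continued fraction of $\theta$.
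\end{theorem}

\begin{theorem}[Self-similarity]\label{thm:similar}
Let $\theta$ be a quadratic irrational, let $x_0\in\mathbb Q(\theta)$, and put $c_0=\gamma_\theta(x_0)$. There are $a\in(0,1)$ and $\sigma\in\D\setminus\{0\}$ such that
\[
 \gamma_\infty(x)=\lim_{n\to\infty}\sigma^{-n}\bigl(\gamma_\theta(x_0+a^nx)-c_0\bigr)
\]
exists locally uniformly and is a quasisymmetric embedding of $\R$. Thus $\sigma^{-n}(\Gamma_\theta-c_0)$ converges to a quasiline invariant under multiplication by $\sigma$. At a regular point of angle $x_0$ in any bicritical family with rotation number $\theta$, the same holds with the same $\sigma$ and, up to a complex factor, the same limit.
\end{theorem}

In the dynamical plane, McMullen's rigidity theorem has been extended to quasicircle maps with one critical point by Lim \cite{Lim23}, and there is a counterpart for circle maps with two cubic critical points \cite{GY21}. Scaling laws in parameter space have been derived from hyperbolicity of renormalization when there is one critical point \cite{DLS20,Lim24}. Our proof does not use a renormalization operator. We do not determine the dimension of $\Gamma_\theta$, nor decide whether it exceeds one.

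Section~\ref{sec:rigidity} proves a uniform rigidity theorem for Siegel boundaries with two critical points, which are allowed to collide. Section~\ref{sec:blowup} uses the conformal radius to rescale a family at a point of $Z$. Section~\ref{sec:universal} combines the two. Rigidity makes two rescaled holomorphic families agree along $\partial Z$ up to a power of the scale. This set is large in the sense of harmonic measure, and it follows that the angle-preserving correspondence is close to a holomorphic map at every scale.

\section{Rigidity of bicritical Siegel boundaries}\label{sec:rigidity}

\subsection{Quasiconformal preliminaries}

We always work in a small neighborhood of a given point of $Z$. The positive constants $C,\kappa,\beta,\varepsilon$, and those implicit in $\lesssim$ and $\asymp$, are uniform there and may change from line to line. Write $\HH$ and $\LL$ for the upper and lower half-planes, $B^-(x,s)=B(x,s)\cap\LL$, and $y(z)=\max\{0,-\Im z\}$. We use two known theorems and two standard lemmas.

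\begin{theorem}[Zhang \cite{Zha11}]\label{thm:zhang}
A fixed Siegel disk of a rational map with bounded-type rotation number $\theta$ is a $K$-quasidisk with a critical point on its boundary. The constant $K$ depends only on $\theta$ and the degree.
\end{theorem}

\begin{theorem}[Beurling's estimate]\label{thm:beurling}
There is $\beta>0$ with the following property. Suppose that a closed set $X$ meets every circle $|t|=\rho$ with $0<\rho<1$. If $e:\D\to\D$ is holomorphic and $|e|\le\eta$ on $X\cap\D$, then $|e|\le\eta^\beta$ on $B(0,1/2)$.
\end{theorem}

This follows from Beurling's projection theorem \cite[Chapter III, Section 9]{GM05} and the two-constants theorem.

\begin{lemma}\label{lem:round}
Let $U\subset\C$ be a topological disk, and let $F:U\to B(x,2s)$ be a proper quasiregular map of bounded degree and dilatation with $F(x)=x$. Let $U'$ be the component of $F^{-1}(B(x,s))$ containing $x$. Then $U'$ contains a disk about $x$ of radius $\asymp\diam U'$. If $D\subset B(x,s)$ is a disk of radius $s/4$, each component of $F^{-1}(D)$ in $U'$ also contains a disk of radius $\asymp\diam U'$.
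\end{lemma}

\begin{proof}
After a quasiconformal uniformization of $U$, the map is a Blaschke product of bounded degree fixing $0$. Then $U'$ has bounded hyperbolic diameter, and the Schwarz lemma supplies the disks. The uniformization is uniformly quasisymmetric on compact subsets.
\end{proof}

\begin{lemma}\label{lem:porous}
Let $X\subset\overline\D$ be measurable. Suppose that for every $w\in X$ there are $N$ disjoint disks $D_l\subset\C\setminus X$ of bounded radius, with $w$ in each concentric disk $CD_l$. Then $\area X\lesssim e^{-\kappa N}$.
\end{lemma}

\begin{proof}
Consider the dyadic squares $Q$ of bounded size for which $C'Q$ contains a Whitney square of $\C\setminus\overline X$ of size comparable to that of $Q$. Each Whitney square serves boundedly many $Q$, so these squares satisfy the Carleson packing condition. Only boundedly many $D_l$ have a given dyadic size, so every point of $X$ lies in $\gtrsim N$ such squares. The John--Nirenberg inequality gives the conclusion.
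\end{proof}

Let $\mathcal L_p:B(0,R(p))\to\Delta_p$ be the linearizing map with $\mathcal L_p'(0)=1$. The radius $R$ is locally bounded away from $0$ and $\infty$. By Theorem~\ref{thm:zhang}, the maps $\zeta\mapsto\mathcal L_p(R(p)\zeta)$ extend to a precompact family of quasiconformal maps. A limit as $p\to p_0$ linearizes $f_{p_0}$ on a Jordan domain with a critical point on its boundary, and this domain must be $\Delta_{p_0}$. Hence $R(p)$ and these maps on $\overline\D$ depend continuously on $p$. After a M\"obius conjugation we may assume that $\overline{\Delta_p}\subset\C$. Set
\[
 u(p)=-\frac{\log R(p)}{2\pi},\qquad H_p(z)=\mathcal L_p(e^{2\pi iz})\quad\text{for }\Im z\ge u(p).
\]
We extend $H_p$ to $\C$ by $H_p(iu(p)+z)=\Pi(k(z))$ for $z\in\LL$. Here $\Pi:\LL\to\C\setminus\overline{\Delta_p}$ is a universal covering with deck transformation $z\mapsto z+1$, and $k$ is the Beurling--Ahlfors extension of the boundary correspondence. The map $k$ commutes with $z\mapsto z+1$, and it is uniformly quasiconformal and bi-Lipschitz in the hyperbolic metric \cite[Chapter IV]{Ahl06}. Define $A_i(p)\in\C/\Z$ by $H_p(A_i(p))=c_i(p)$. Then
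\[
 u=\max\{\Im A_1,\Im A_2\},\qquad\text{and}\qquad \alpha=A_2-A_1\ \text{ on }Z.
\]

\subsection{Chains and their inverse branches}

Fix $p\in Z$, $i\in\{1,2\}$ and $a>0$. Take integers $n_j$, $j\ge0$, with $n_0=0$, $n_{j+1}-n_j\in\{0,1\}$ and $n_{j+C}>n_j$. The associated \emph{chain} consists of the maps
\[
 h_j(z)=H_p(A_i(p)+n_j\theta+az),\qquad F_j=h_{j+1}^{-1}\circ f_p^{\,n_{j+1}-n_j}\circ h_j .
\]
The branch is chosen so that $F_j$ is the identity on $\Hb$. It is defined on a fixed neighborhood of $\R$, where its critical points are real. Let $S_j$ be the set of these points, with multiplicities. Steps with $n_{j+1}=n_j$ are called idle; they will be used to synchronize two maps.

Write $F_{j,n}=F_{n-1}\circ\dots\circ F_j$. These maps are holomorphic in the charts $h_j$, and hence are uniformly quasiregular. Since $\theta$ has bounded type, for every interval $I$ of length $s\le1$ and every window of $m$ consecutive times,
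\begin{equation}\label{eq:count}
 \#\{j:S_j\cap I\ne\emptyset\}\lesssim1+ms,\qquad\text{and this number is positive if }ms\ge C.
\end{equation}

\begin{theorem}\label{thm:rigid}
Suppose that two chains satisfy $S_j\cap(-\delta,\delta)=\wt S_j\cap(-\delta,\delta)$ for all $j\ge0$. Then $v=\log(\wt h_0'/h_0')$ extends H\"older continuously to a neighborhood of $0$ in $\Hb$. The neighborhood and the H\"older bounds are uniform.
\end{theorem}

As in \cite{McM98}, the reason is that most points near the Siegel boundary fall into the disk. In place of a conjugacy, we shall use an average of the successive lifts that occur in Sullivan's pullback argument.

We may decrease $\delta$ freely. All points considered below lie in a neighborhood of $0$ that is small compared with $V=B(0,\delta)$. Let $B=B(x,s)$ with $x$ real. The \emph{pullback} of $B$ under $F_{j,n}$ is obtained by taking, at each step, the component of the preimage containing $x$. As long as these components stay small, they are topological disks meeting $\Hb$ in $B\cap\Hb$, and the step $F_j$ is proper of degree $1+\#(S_j\cap B)$.

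Take loops around the critical values of one step, joined to a base point through $B\cap\HH$. Each loop permutes the sheet of the identity cyclically with one new sheet, or with two for a double critical point. Different loops use different new sheets, since the covering is connected. Thus the covering is determined by $S_j\cap B$. This has two consequences.
\begin{enumerate}[label=(P\arabic*)]
\item The set $S_j$ cuts $B\cap\R$ into relatively closed intervals, called \emph{gaps}; a double point also counts as a degenerate gap. Over the part of the image in $\LL$ there is one inverse branch of $F_j$ for each gap. It takes values in $\LL$, and its real fixed points are exactly the points of that gap.
\item For two chains as in Theorem~\ref{thm:rigid} and $B\subset V$, the identity of $B$ lifts step by step to homeomorphisms between the pullbacks. These are the identity on $B\cap\Hb$, match inverse branches with the same gap, and are uniformly quasiconformal.
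\end{enumerate}

By Lemma~\ref{lem:round}, the one-step pullback of $B(x,s)$ lies between $B(x,s/C)$ and $B(x,Cs)$. Let $G:V^-\to\LL$ be the inverse branch of $F_j$ with gap $J$. Then
\begin{equation}\label{eq:onestep}
 |G(\zeta)-x|\asymp|\zeta-x|\quad\text{for }x\in J,\qquad\text{and}\qquad
 \dist(\Re G(\zeta),J)\lesssim y(G(\zeta)).
\end{equation}
For the first estimate, note that $G(B^-(x,s))$ lies in the pullback of $B(x,s)$. For the second, $z=G(\zeta)$ lies in the pullback of $B(\Re z,Cy(z))$, so $G$ fixes a real point of this disk by (P1).

Let $k_j:\LL\to\LL$ be the reparametrization of $k$ with $h_j=\Pi\circ k_j$. Write $\omega_j(z,I)$ for the harmonic measure of $k_j(I)$ in $\LL$ at $k_j(z)$.

\begin{lemma}\label{lem:harmonic}
Let $I\subset J$ be an interval with $I\cup\{\zeta\}\subset B(x,\rho)$, where $x$ is real, and let $\ell_j$ be the length of $k_j([x-\rho,x+\rho])$. Then
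\[
 \omega_j(G(\zeta),I)\ge(1-C\ell_{j+1}^2)\,\omega_{j+1}(\zeta,I).
\]
If $\dist(G(\zeta),S_j)\lesssim y(G(\zeta))$, the right side may be multiplied by $1+\kappa$. Over a window of length $m$, one has $\sum\ell_j^2\lesssim\rho^\beta(1+m\rho)$.
\end{lemma}

\begin{proof}
Put $Q=|k_{j+1}(I)|\,y(k_{j+1}(\zeta))$. Replacing $\LL$ by $V^-$ lowers $\omega_{j+1}(\zeta,I)$ by $O(Q)$, whereas $\omega_{j+1}(\zeta,I)\gtrsim Q/\ell_{j+1}^2$. By the maximum principle, $G$ does not decrease the harmonic measure of $I$. This proves the first claim.

For the second, apply Lemma~\ref{lem:round} to a disk of radius $y(G(\zeta))$ about the nearby point of $S_j$. It gives a disk $D\subset\LL$ of definite hyperbolic size, at bounded hyperbolic distance from $G(\zeta)$, with $F_j(\overline D)\subset\HH$. The image of $G$ omits $\overline D$. By Harnack's inequality, removing $\overline D$ from $\LL$ lowers the harmonic measure at $G(\zeta)$ by a definite factor.

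Finally, $\ell_j\lesssim\rho^\beta$. Also $\sum\ell_j\lesssim1+m\rho$, because the rotated intervals cover $\R/\Z$ with multiplicity $\lesssim1+m\rho$.
\end{proof}

The summation of losses in the next proof follows an idea of de Faria and de Melo \cite{dFdM00}.

\begin{lemma}[Short pullbacks]\label{lem:short}
If $m\ge1$ and $ms\le\kappa$, the pullback of $B(x,s)$ under $F_{j,j+m}$ has bounded degree and lies between $B(x,s/C)$ and $B(x,Cs)$.
\end{lemma}

\begin{proof}
Let $\rho=C_1s$, with $C_1$ to be chosen, and assume $m\rho\le1$. By \eqref{eq:count}, the number of times at which $S_i$ meets $B(x,\rho)$ is bounded independently of $C_1$. Each such step multiplies the outer radius of the pullback by a bounded factor.

Consider a run of other times, starting from a domain in $B(x,s')$, and let $I=[x-2s',x+2s']$. Points of $B^-(x,s')$ see $I$ with definite harmonic measure. By Lemma~\ref{lem:harmonic}, at least half of this measure is retained as long as their preimages stay in $B(x,\rho)$, provided $\rho$ is small. This in turn keeps the preimages in $B(x,Cs')$. For $C_1$ large, induction therefore keeps all pullbacks in $B(x,\rho)$. Apply this to $2s$ and use Lemma~\ref{lem:round}.
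\end{proof}

Fix $\kappa_0<1/2$ so small that, when $ms\le\kappa_0$, the lemma applies to all radii up to $4Cs$. In particular, an orbit starting in $B(x,2s)$ stays in $B(x,2Cs)$ for $\lfloor\kappa_0/s\rfloor$ steps. We refer to this as \emph{trapping}. The next lemma plays the role of complex bounds.

\begin{lemma}[Long pullbacks]\label{lem:long}
There are $L$ and $\delta_1>0$ with the following property. Let $z_j$, $j_0\le j\le n$, be an orbit in $B^-(0,\delta_1)$, and let $G_j$ be the branch with $G_j(z_{j+1})=z_j$. For every $z_n'\in B^-(0,\delta_1)$, the backward orbit $z_j'=G_j(z_{j+1}')$ is defined, and
\[
 |z_j'-z_j|\le L\Bigl(y(z_j)+\frac1{n-j}\Bigr)\qquad\text{for }j_0\le j<n.
\]
\end{lemma}

\begin{proof}
We choose $L$ large, then $m_1$ large, and then $\delta_1$ small. Put $s_j=y(z_j)+1/\max\{n-j,m_1\}$. We prove $|z_j'-z_j|\le Ls_j$ by downward induction. For $n-j\le m_1$, this follows from \eqref{eq:onestep} and the choice of $\delta_1$.

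Otherwise let $s=s_j$, $x=\Re z_j$ and $m=\lfloor\kappa_0/s\rfloor\le(n-j)/2$. For $j\le i\le j+m$, trapping gives $|z_i-x|\lesssim s$, and so $s_i\lesssim s$. By \eqref{eq:onestep}, the gap of every such $G_i$ meets one interval $I=[x-Cs,x+Cs]$. Hence $R_i=|z_i'-x|$ satisfies $R_i+s\asymp R_{i+1}+s$. Together with the induction hypothesis, this gives $R_i\lesssim Ls$ throughout the window, including $i=j$. Suppose that $|z_j'-z_j|>Ls$, so that $R_j\ge(L-1)s$.

\step{Step 1. Distant points are nontangential.}
We claim that, for a large constant $C_2$,
\[
 j\le i\le j+m/2\ \text{ and }\ R_i\ge C_2s\quad\Longrightarrow\quad y(z_i')\ge R_i/C_2 .
\]
Otherwise put $s'=R_i/C_2$. For the next $\lfloor\kappa_0/(4s')\rfloor$ steps, trapping and \eqref{eq:onestep} show that the gaps meet $B(\Re z_i',Cs')$. They also meet $I$. Thus an interval of length $(C_2-C)s'$ contains no critical point during this time, contrary to \eqref{eq:count}.

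\step{Step 2. Compare two bounds for harmonic measure.}
Let $W_i=-\log\omega_i(z_i',I)$. Whenever Step 1 applies, quasisymmetry of $k_i$ gives
\[
 1+W_i\asymp\log(R_i/s).
\]
There are boundedly many exceptional times, at which $S_i$ meets $I$. At these times $1+W_i$ changes by a bounded factor. At the other times $I$ lies in the gap, and Lemma~\ref{lem:harmonic}, with $\rho\asymp Ls$, gives $W_{i+1}\ge W_i-C\ell_{i+1}^2$. The sum of these losses is $O(L(Ls)^\beta)$, which is at most one by our choices. By induction, $R_i\ge L^\kappa s$ throughout the first half of the window, with $\kappa$ independent of $L$.

By \eqref{eq:count}, this half contains $\gtrsim L^\kappa$ times at which $S_i$ meets $B(x,L^\kappa s)$. A definite proportion of them lie in one run without exceptional times. Each of these increases $W_i$ by a definite amount, by Step 1 and Lemma~\ref{lem:harmonic}. Hence $W_i\gtrsim L^\kappa$ for some $i$. Since $W_i\lesssim\log L$, this is impossible for large $L$.
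\end{proof}

Thus $G_{j,n}=G_j\circ\dots\circ G_{n-1}$ is univalent on the whole of $B^-(0,\delta_1)$. We may apply the Schwarz lemma and Koebe's theorem to it in the charts $k_j$.

\subsection{Averaging the lifts}

Consider two chains as in Theorem~\ref{thm:rigid}, and let $\Phi_j$ be the one-step lift of the identity of $V$ given by (P2). To an orbit $z_j,\dots,z_n$ of the first chain we associate an orbit of the second. Put $\wt z_n=z_n$, and define backwards
\[
 \wt z_i=\wt G_i(\wt z_{i+1})\ \text{ if }z_{i+1}\in\LL,\qquad
 \wt z_i=\Phi_i(z_i)\ \text{ if }z_{i+1}\in\Hb .
\]
Here $\wt G_i$ has the same gap as the branch taking $z_{i+1}$ to $z_i$. Write $\wt z_j=\Psi_{j,n}(z_j)$.

\begin{lemma}\label{lem:lift}
There is $\delta_2>0$ such that this construction is defined and injective for orbits in $B(0,\delta_2)$. If $z_i\in\LL$, the hyperbolic distance between $z_i$ and $\wt z_i$ is bounded. The map $\Psi_{j,n}$ is the identity on $\Hb$ and is locally quasiconformal with uniformly bounded dilatation.
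\end{lemma}

\begin{proof}
We prove by downward induction that $\wt z_j$ exists and $|\wt z_j-z_j|\lesssim y(z_j)$. We may assume $s=y(z_j)>0$. Put $x=\Re z_j$ and $m=\min\{n-j,\lfloor\kappa_0/s\rfloor\}$. By Lemma~\ref{lem:short} and (P2), $\Psi_{j,j+m}$ agrees on $B(x,2s)$ with the lift of the identity of a disk $B(x,Cs)$. So the orbit $\Psi_{i,j+m}(z_i)$, $j\le i\le j+m$, stays within $O(s)$ of $x$.

If $j+m=n$ or $z_{j+m}\in\Hb$, this is the required orbit. Otherwise the required orbit is obtained by pulling back $\wt z_{j+m}$ along the same branches. Lemma~\ref{lem:long}, applied to the second chain, gives its existence and the estimate.

Exchanging the chains inverts the construction. After decreasing $\delta_2$, this gives injectivity and $|\wt z_j-z_j|\lesssim y(\wt z_j)$, and hence the bound on hyperbolic distance. Near a real point, $\Psi_{j,n}$ is the lift of the identity of a small disk. Near any other point, it is obtained from $\Psi_{j+1,n}$ by composing with $F_j$ and a local inverse of $\wt F_j$. These maps are holomorphic in the charts, so the dilatation in the charts does not increase.
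\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $B=B(x,r)$, where $x$ is real, $|x|<\delta_2/2$ and $r$ is small. Normalize $h_0$ and $\wt h_0$ by affine maps so that they vanish at $x$ and the images of $B$ have diameter one. We identify $B$ with $h_0(B)$; areas and derivatives refer to the variable $w=h_0(z)$. Put $\psi_n=\wt h_0\circ\Psi_{0,n}\circ h_0^{-1}$. This map is conformal where $z_n\in\HH$, and it equals $\psi_0$ on $B\cap\HH$.

\step{Step 1. Attach a clock to each orbit.}
Write $y_j=y(z_j)$ and $\tau_n=y_0+\dots+y_{n-1}$. Let $t=\varepsilon_0\log(1/r)$. We claim that, for small $\varepsilon_0$, the orbit of a point of $B$ stays in $B(x,\sqrt r)$ as long as $\tau_n<t+2$.

Divide the orbit into stages. A stage beginning at height $s$ ends when the height is at most $s/2$, or else after $\lfloor\kappa_0/s\rfloor$ steps. By trapping, the displacement during the stage is $O(s)$. A stage of the second kind advances the clock by at least $\kappa_0/4$, so there are $O(t)$ of them. The total displacement is therefore at most $e^{Ct}r$, which proves the claim. In particular, $\psi_n$ is defined and uniformly bounded on the open set $O_n=\{\tau_n<t+2\}\subset B$.

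\step{Step 2. Most orbits enter the Siegel disk.}
Let $X_T=B\setminus\{\tau_T\le t,\ z_T\in\Hb\}$. These sets decrease to a set $X$. For $z\in X$, define $j_0=0$ and $j_{l+1}=j_l+\lfloor\kappa_0/y_{j_l}\rfloor$. Each window $[j_l,j_{l+1})$ advances the clock by a bounded amount. Hence the orbit remains in $\LL$ during the first $\kappa t$ windows.

By \eqref{eq:count}, the $l$-th window contains a critical point at distance $O(y_{j_l})$ from $z_{j_l}$. Pull back a disk of radius $y_{j_l}$ about this point through the window. The degree is bounded and at least two. Lemma~\ref{lem:round} gives a disk $D_l\subset\LL$ of definite hyperbolic size, at bounded hyperbolic distance from $z_{j_l}$, whose points enter $\HH$ during the window. Their clocks advance by $O(1)$ in this time.

By the Schwarz lemma, orbits starting in $G_{0,j_l}(D_l)$ have heights comparable to those of $z$ up to time $j_l$. So they avoid $X$ when $l\le\kappa t$ and $\kappa$ is small. The sets $G_{0,j_l}(D_l)$ are disjoint, because their entry times differ. Koebe's theorem now gives the hypothesis of Lemma~\ref{lem:porous}, with $N\asymp t$. We can therefore fix $T$ with
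\[
 \area X_T\lesssim e^{-\kappa t}.
\]

\step{Step 3. Average the lifts.}
Let $\phi$ be a smooth nonincreasing function, with bounded first and second derivatives, equal to $1$ on $(-\infty,t]$ and to $0$ on $[t+1,\infty)$. Set
\[
 \pi_n=\phi(\tau_n)-\phi(\tau_{n+1})\ \ (n<T),\qquad \pi_T=\phi(\tau_T),\qquad
 \psi=\sum_{n=0}^T\pi_n\psi_n .
\]
The functions $\pi_n$ form a partition of unity on $B$ subordinate to the sets $O_n$. Hence $\psi$ is bounded, lies in $W^{1,2}_{\rm loc}$, and equals $\psi_0$ on $B\cap\HH$. Moreover, $\bar\partial\psi=0$ almost everywhere outside $X_T$. At a given point, let $N\le T$ be the last index with $\tau_N<t+2$. Then
\[
 \bar\partial\psi=\sum_{n\le N}\pi_n\bar\partial\psi_n+\sum_{n<N}(\psi_n-\psi_N)\,\bar\partial\pi_n .
\]
Terms with $y_n=0$ vanish almost everywhere. For the others, put $\sigma_n=y_n/\|Dz_n\|$. The Schwarz lemma gives $\sigma_j\gtrsim\sigma_n$ for $j\le n$, so $|\nabla\tau_n|\lesssim t/\sigma_n$. Consequently, for $n<T$,
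\[
 \pi_n\lesssim y_n,\qquad |\nabla\pi_n|\lesssim t\,y_n/\sigma_n .
\]
The points $\psi_n(w)$ and $\psi_N(w)$ are the images of $z_n$ and $\Psi_{n,N}(z_n)$ under the same map $\wt h_0\circ\wt G_{0,n}$. Lemma~\ref{lem:lift} and Koebe's theorem give $|\psi_n-\psi_N|\lesssim\sigma_n\|D\psi_n\|$. Thus
\[
 |\bar\partial\psi|\lesssim\mathbf 1_{X_T}\Bigl(\pi_T\mathbf 1_{\{y_T>0\}}\|D\psi_T\|+t\sum_{n\le N}y_n\|D\psi_n\|\Bigr).
\]
The first term in parentheses has bounded $L^2$ norm, since $\psi_T$ is bounded, injective and quasiconformal. For the sum, change variables by $\psi_n$ and use $\wt z_n=z_n$:
\[
 \sum_{n\le T}\int_{O_n}y_n\|D\psi_n\|^2\lesssim\int\sum_{n\le T:\ \wt w\in\psi_n(O_n)}\wt y_n(\wt w)\lesssim t .
\]
To obtain the last inequality, apply Lemma~\ref{lem:lift} with the largest $n$ occurring in the sum; the heights of the two orbits are comparable up to that time. Two applications of the Cauchy--Schwarz inequality now give
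\[
 \|\bar\partial\psi\|_{L^1}\lesssim t^2(\area X_T)^{1/2}\lesssim r^\varepsilon .
\]

\step{Step 4. Approximate by a conformal map.}
Write $\psi=g+e$, where $e$ is the Cauchy transform of $\bar\partial\psi$. Then $\|e\|_{L^1(B)}\lesssim r^\varepsilon$, so $g$ is holomorphic and locally bounded on $B$. At a point of $B\cap\HH$ whose distance from the Siegel boundary is $\rho$, we have $|e^{(l)}|\lesssim r^\varepsilon\rho^{-l-1}$ for $l=0,1,2$.

We claim that $|g'(0)|\gtrsim1$ for small $r$. Along a sequence with $r\to0$, the normalized charts $z\mapsto h_0(x+rz)$ and $z\mapsto\wt h_0(x+rz)$ subconverge to quasiconformal embeddings of $\D$. Let $D^\pm$ and $\wt D^\pm$ be the images of the two half-disks. A limit of $g$ maps $D^+$ bijectively onto $\wt D^+$. Outside $X_T$ we have $\psi=\psi_T$, which takes the exterior of one Siegel disk into the exterior of the other. So the limit maps no point of $D^-$ into $\wt D^+$. Its local degree at $0$ is therefore one, as claimed.

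Take $z=x+iy$ with $y=r^{1+\varepsilon_1}$. For small $\varepsilon_1$, quasisymmetry gives $r^{\varepsilon/4}\le\rho\lesssim y^{\varepsilon_2}$. At this point $|\psi_0''/\psi_0'|\lesssim1$, and so
\[
 y\,|v'(x+iy)|\asymp\rho\,|\psi_0''/\psi_0'|\lesssim y^{\varepsilon_2}.
\]
Integrating this estimate proves the theorem.
\end{proof}

The image under $h_0$ of the hyperbolic geodesic from $0$ to $z\in\Hb$ has length $\lesssim|h_0(z)-h_0(0)|$. Integrating $\wt h_0'=e^vh_0'$ along it gives
\begin{equation}\label{eq:taylor}
 \wt h_0(z)-\wt h_0(0)=e^{v(0)}\bigl(h_0(z)-h_0(0)\bigr)\bigl(1+O(|z|^\varepsilon)\bigr).
\end{equation}

\subsection{Matching the critical points}

Assume \eqref{eq:modular}. For $x\in\Lambda_\theta$, define the integer $\nu(x)$ by $x\equiv\nu(x)\theta\pmod1$, and define $\wt\nu$ on $\Lambda_{\wt\theta}$ in the same way. A direct calculation gives
\begin{equation}\label{eq:nu}
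 a\Lambda_\theta=\Lambda_{\wt\theta},\qquad \wt\nu(ax)=\nu(x)/a-k_3x .
\end{equation}
Call $x_0\in\R$ \emph{admissible} if $x_0\notin\Lambda_\theta$, or if $\operatorname{sign}\nu(x_0)=\operatorname{sign}\wt\nu(ax_0+b)$. By \eqref{eq:nu}, a bounded interval contains only finitely many points that are not admissible.

Take two bicritical families with rotation numbers $\theta$ and $\wt\theta$, and base parameters whose angles have real lifts $x_0$ and $ax_0+b$. Put
\[
 \mathcal N_i(p,z)=\frac{H_p'(z)}{H_p(z)-c_i(p)},\qquad\Im z>u(p).
\]

\begin{lemma}\label{lem:match}
Suppose that $x_0$ is admissible. If $p\in Z$ and $\wt p\in\wt Z$ are close to the base parameters and $\wt\alpha(\wt p)=a\alpha(p)+b$, then for $i=1,2$,
\[
 r\,\mathcal N_i(p,A_i(p)+rz)=ar\,\wt{\mathcal N}_i(\wt p,\wt A_i(\wt p)+arz)+O(r^\varepsilon),
\]
uniformly for $z$ in a compact subset of $\HH$.
\end{lemma}

\begin{proof}
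By symmetry, take $i=1$. We use chains with scale factors $1$ and $a$. Put $x_1=0$, $x_2=\alpha(p)$, $b_1=0$ and $b_2=b$. The point $x\in(-\delta,\delta)$ visits $c_l$ if and only if $x_l-x\in\Lambda_\theta$, and it does so at time $n=\nu(x_l-x)\in\Z$. For the second map the condition is the same, and the time is $\wt n=\wt\nu(a(x_l-x)+b_l)=n/a+O(1)$.

We claim that this correspondence preserves the order of visits, including ties. Only pairs of visits with bounded time difference need to be considered. Take $\delta$ and $|\alpha(p)-x_0|$ small. Then such a pair consists of one visit to each critical point, and it can occur only if $x_0\in\Lambda_\theta$. Its time differences for the two maps are $\nu(x_0)$ and $\wt\nu(ax_0+b)$, which have the same sign. This proves the claim.

The visits of $x=0$ at time zero correspond, and the intervals between successive visits are bounded. By inserting idle steps we obtain two chains satisfying Theorem~\ref{thm:rigid}. The conclusion follows from that theorem and \eqref{eq:taylor}, since both sides are bounded by Koebe's theorem.
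\end{proof}

\section{Rescaling limits in parameter space}\label{sec:blowup}

\subsection{The conformal radius}

The radius of convergence of $\mathcal L_p$ is $R(p)$. Indeed, the derivative of an extension across the circle would vanish on a dense orbit of the rotation. Hadamard's formula and Fatou's lemma then show that the continuous function $u$ is subharmonic.

The functions $\mathcal N_i$ are holomorphic in $(p,z)$ and have no zeros. For a large constant $C_*$, Koebe's theorem and quasisymmetry give
\begin{equation}\label{eq:detect}
 E_i(p,z):=\log\frac{C_*}{y\,|\mathcal N_i(p,z)|}\asymp1+\log\frac{|z-A_i(p)|}{y},\qquad y=\Im z-u(p)\in(0,1].
\end{equation}
The distance is measured in $\C/\Z$. Write $\Sigma=\partial Z$. The relation between harmonicity of $u$ and holomorphic motion goes back to Sullivan; see \cite{Zak16,Che20}. We need it in the following form.

\begin{lemma}\label{lem:support}
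If $c_i(p)\in\partial\Delta_p$ for every $p$ on the boundary of a small disk, then the same holds in the disk, and $A_i$ is holomorphic there. The Laplacian of $u$ has support $\Sigma$. Every small circle centered at a point of $\Sigma$ meets $\Sigma$.
\end{lemma}

\begin{proof}
On the boundary circle put $w(p,\zeta)=\mathcal L_p(e^{2\pi iA_i(p)}\zeta)$ for $\zeta\in\overline\D$. The functions $w(p,\lambda^n)=f_p^n(c_i(p))$ have uniformly small oscillation on the circle. By induction and the maximum principle, they stay away from the poles of $f_p$ and are holomorphic in the disk. By density of $\{\lambda^n\}$ and Cauchy's formula, $w$ extends to a bounded function, holomorphic in both variables and continuous up to $|\zeta|=1$. It satisfies
\[
 f_p(w(p,\zeta))=w(p,\lambda\zeta),\qquad w(p,0)=0,\qquad w(p,1)=c_i(p).
\]
So $w(p,\D)\subset\Delta_p$, and $w(p,\zeta)=\mathcal L_p(\varkappa(p)\zeta)$ with $\varkappa$ holomorphic. Since $c_i(p)\notin\Delta_p$, we have $|\varkappa|=R$. This proves the first claim, and shows that $u$ is harmonic in the disk.

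The complement of $\Sigma$ is the disjoint union of three open sets: the interior of $Z$, and the two sets on which only one $c_i$ lies on $\partial\Delta_p$. Hence $u$ is harmonic off $\Sigma$. Conversely, suppose that $u$ is harmonic near $q\in Z$. Write $u=\Im B$ with $B$ holomorphic and $B(q)=A_i(q)$. The functions $E_i(p,B(p)+iy)$ are positive and harmonic in $p$, and they stay bounded at $q$ as $y\to0$. Harnack's inequality and \eqref{eq:detect} give $A_i=B$ near $q$. As this holds for both $i$, the point $q$ is interior to $Z$.

Finally, a circle avoiding $\Sigma$ lies in one of the three open sets, so $u$ is harmonic inside it.
\end{proof}

\subsection{Rescaled families}

We measure parameter disks by
\[
 M(q,\rho)=\inf\Bigl\{\sup_{B(q,\rho)}|u-u_0|:\ u_0\text{ harmonic on }B(q,\rho)\Bigr\}.
\]
A \emph{rescaling} is a sequence $(q_n,\rho_n,r_n)$ with $q_n\in Z$, $\rho_n\to0$, $r_n\to0$ and $M(q_n,2\rho_n)\lesssim r_n$. Choose holomorphic functions $B_n$ on $B(q_n,2\rho_n)$ with $B_n(q_n)=0$ and $|u-u(q_n)-\Im B_n|\lesssim r_n$. For $p=q_n+\rho_nt$ with $|t|<2$, put
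\begin{gather*}
 N_{i,n}(t,z)=r_n\,\mathcal N_i\bigl(p,A_i(q_n)+B_n(p)+r_nz\bigr),\\
 U_n(t)=\frac{u(p)-u(q_n)-\Im B_n(p)}{r_n},\qquad
 \xi_{i,n}(t)=\frac{A_i(p)-A_i(q_n)-B_n(p)}{r_n}.
\end{gather*}
We use the representative of $\xi_{i,n}$ closest to $0$. For bounded $z$, estimate \eqref{eq:detect} holds with $N_{i,n},U_n,\xi_{i,n}$ in place of $\mathcal N_i,u,A_i$.

We pass to subsequences freely. The pairs $N_n=(N_{1,n},N_{2,n})$ converge on $\{|t|<2,\ \Im z>C\}$ to a holomorphic pair $N$. Since $\xi_{i,n}(0)=0$, neither component vanishes identically. By Hurwitz's theorem they have no zeros, so \eqref{eq:detect} shows that the functions $\xi_{i,n}$ are locally uniformly bounded.

Let $t_n\to t$, and suppose that $U_n(t_n)\to U$ and $\xi_{i,n}(t_n)\to\xi_i$. Then $N(t,\cdot)$ continues to $\{\Im z>U\}$, where it satisfies \eqref{eq:detect} with these data, and $U=\max\Im\xi_i$. Call a boundary point $\xi$ \emph{singular} for $N_i(t,\cdot)$ if $yN_i(t,\xi+iy)$ does not tend to zero with $y$. By \eqref{eq:detect}, such a point exists exactly when $\Im\xi_i=U$, and then it equals $\xi_i$.

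It follows that $\{\Im z>U\}$ is the largest half-plane to which $N(t,\cdot)$ continues. Thus $U=U(t)$ depends only on $t$. Consequently $U_n\to U$ locally uniformly, and $U$ is continuous. If the points $t_n$ correspond to parameters in $Z$, both components of $N(t,\cdot)$ have singular points. Note also that
\begin{equation}\label{eq:angle}
 \xi_{2,n}(t)-\xi_{1,n}(t)=\frac{\alpha(p)-\alpha(q_n)}{r_n}\qquad\text{for }p\in Z .
\end{equation}

Two uniform estimates follow by contradiction. Boundedness of $\xi_{i,n}$ gives the first one below. Continuity of $U$ gives $M(q,\kappa\rho)\le M(q,\rho)/2$ for a fixed $\kappa$ and all small $\rho$, and hence the second. For nearby $p,q\in Z$ and small $\rho'\le\rho$,
\begin{equation}\label{eq:holder}
 |\alpha(p)-\alpha(q)|\lesssim M(q,2|p-q|),\qquad M(q,\rho')\lesssim(\rho'/\rho)^\beta M(q,\rho).
\end{equation}

For two rescaling limits, write $N(t)\sim\wt N(s)$ if $N(t,z)=\wt N(s,z+\zeta)$ for some constant $\zeta$ and all $z$ with large imaginary part.

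\begin{lemma}\label{lem:identity}
Let $\Omega\subset B(0,2)$ be a domain, and let $g:\Omega\to B(0,2)$ be holomorphic. If $N(t)\sim\wt N(g(t))$ on a set with an accumulation point in $\Omega$, then this holds throughout $\Omega$, and $U-\wt U\circ g$ is harmonic.
\end{lemma}

\begin{proof}
Suppose that the relation holds at distinct points $t_l\to t_0\in\Omega$, with shifts $\zeta_l$. Then $\Im\zeta_l=\wt U(g(t_l))-U(t_l)$, and \eqref{eq:detect} shows that $\zeta_l$ is bounded. So we may assume $\zeta_l\to\zeta_0$. The function $N_1(t_0,\cdot)$ is nonconstant by \eqref{eq:detect}; choose a high point $z_*$ at which its derivative is nonzero. The equation $N_1(t,z_*)=\wt N_1(g(t),z_*+\zeta)$ has a unique holomorphic solution $\zeta(t)$ near $(t_0,\zeta_0)$, and $\zeta(t_l)=\zeta_l$. By the identity theorem, the full relation holds near $t_0$ with shift $\zeta(t)$. There $\wt U\circ g-U=\Im\zeta$. Connectedness completes the proof.
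\end{proof}

\subsection{Arc points}

Call $p_0\in Z$ an \emph{arc point} if $Z$ is, near $p_0$, an open Jordan arc on which $\alpha$ is injective. Every point of $\Gamma_\theta$ is an arc point. Part (i) below is a local form of the boundary correspondence lemma of Fu and Su \cite[Lemmas 2.5 and 4.1]{FS26}, and we use their harmonic measure argument.

\begin{lemma}\label{lem:arc}
The following statements hold near an arc point.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The angle extends to a quasiconformal homeomorphism $\hat\alpha$ with $Z=\hat\alpha^{-1}(\R)$.
\item $M(q,\rho)\asymp\diam\hat\alpha(B(q,\rho))$ for $q\in Z$ and small $\rho$.
\item Take a rescaling with $r_n\asymp M(q_n,\rho_n)$, and let $Z^*$ be the limit of $(Z-q_n)/\rho_n$ in $B(0,2)$. If $t\in Z^*$ and $N(t')\sim N(t)$, then $t'=t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The arc $Z=\Sigma$ cuts a small Jordan neighborhood into two Jordan domains. By Lemma~\ref{lem:support}, they can be labeled $\Omega_1,\Omega_2$ so that only $c_i$ lies on $\partial\Delta_p$ for $p\in\Omega_i$.

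(i) On $\overline{\Omega_1}$ put $h_p(z)=H_p(A_1(p)+z)$. For $z\in\Hb$ this is holomorphic in $p\in\Omega_1$. Fix $p_1\in\Omega_1$, let $z_0\in\HH$ be the complex conjugate of $A_2(p_1)-A_1(p_1)$, and put $\eta=\Im z_0$. Let $J\subset Z$ be an arc of definite harmonic measure in $\Omega_1$ at $p_1$.

The positive harmonic function $E_2(p,A_1(p)+z_0)$ is bounded at $p_1$. By \eqref{eq:detect}, $\alpha(J)$ contains a point $x$ with $|x-z_0|\lesssim\eta$. Now consider the harmonic function
\[
 \log\left|\frac{c_2(p)-h_p(x)}{c_2(p)-h_p(z_0)}\right| .
\]
By quasisymmetry, it is bounded above on $\Omega_1$ and bounded below at $p_1$. If $|\alpha(J)|\le\eta$, it is at most $C+\kappa\log(|\alpha(J)|/\eta)$ on $J$. Hence $|\alpha(J)|\gtrsim\eta$.

Uniformize $\Omega_1$ by $\HH$, and apply these estimates to four adjacent intervals of equal length. Since $\alpha$ is monotone, the images of the middle two both have length $\asymp\eta$. So $\alpha$ is locally quasisymmetric in this coordinate, and it extends quasiconformally to $\Omega_1$ near $p_0$. The same holds for $\Omega_2$, with values in the opposite half-plane. The inverse of the combined map is quasiconformal off $\R$, and hence quasiconformal.

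(ii) The lower bound follows from \eqref{eq:holder}. For the upper bound, define $A=A_1$ on $\overline{\Omega_1}$ and $A=A_2-\hat\alpha$ on $\overline{\Omega_2}$. This function is continuous. On $\Omega_i$ we have $|A_i'|=|\nabla u|$, which is square integrable because $u$ is bounded and subharmonic. Composing with $\hat\alpha^{-1}$ straightens $Z$ and shows that $A\in W^{1,2}_{\rm loc}$, with $\bar\partial A=-\mathbf 1_{\Omega_2}\bar\partial\hat\alpha$.

By Gehring's reverse H\"older inequality, the Cauchy transform of the restriction of $\bar\partial A$ to $B(q,\rho)$ is $O(\diam\hat\alpha(B(q,\rho)))$. So $A$ is within this distance of a holomorphic function on the disk. The difference $u-\Im A$ satisfies the same bound.

(iii) The maps $(\hat\alpha(q_n+\rho_nt)-\alpha(q_n))/r_n$ converge to a quasiconformal embedding $\alpha^*$, and $Z^*=(\alpha^*)^{-1}(\R)$. On $Z^*$, equation \eqref{eq:angle} identifies $\alpha^*$ with the difference of the singular points. It is therefore enough to prove that $t'\in Z^*$.

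Otherwise let $\Omega$ be the component of $B(0,2)\setminus Z^*$ containing $t'$; say it lies on the side of $\Omega_1$. There $\xi_{1,n}$ converges to a holomorphic function $\xi_1$ with $\Im\xi_1=U$. Since $N(t')\sim N(t)$, the function $N_2(t',\cdot)$ has a singular point $\xi_1(t')+x$ with $x$ real. Harnack's inequality, used as in Lemma~\ref{lem:support}, shows that $\xi_1(s)+x$ is singular for $N_2(s,\cdot)$ for every $s\in\Omega$. Letting $s$ tend to $Z^*$ in \eqref{eq:detect}, we find that $\alpha^*=x$ on an arc of $Z^*$. This is impossible.
\end{proof}

\section{Universality and self-similarity}\label{sec:universal}

Throughout this section we compare a bicritical family of rotation number $\theta$ with the cubic family of rotation number $\wt\theta$. We assume \eqref{eq:modular}, work near a point of $Z$ with admissible angle, and put
\[
 \Xi(p)=\gamma_{\wt\theta}(a\alpha(p)+b).
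\]
For $q\in\Sigma$ and small $\rho$, set $r=M(q,2\rho)>0$ and
\[
 d=|\gamma_{\wt\theta}(a\alpha(q)+b+ar)-\Xi(q)|,\qquad
 \Xi_{q,\rho}(t)=\frac{\Xi(q+\rho t)-\Xi(q)}d\quad\text{for }t\in\frac{\Sigma-q}\rho .
\]
Call the pair $(q,\rho)$ \emph{$D$-doubling} if $M(q,2\rho)\le D\,M(q,\rho)$.

\subsection{Holomorphic approximation at one scale}

Let $(q_n,\rho_n)$ be $D$-doubling pairs with $\rho_n\to0$. Then $(q_n,\rho_n,r_n)$ is a rescaling of the first family. By Lemma~\ref{lem:arc}(ii), $(\Xi(q_n),d_n,ar_n)$ is a rescaling of the cubic family. Denote the limits by $N,U$ and $\wt N,\wt U$. Write $\Xi_n$ for $\Xi_{q_n,\rho_n}$ and $\Sigma_n$ for its domain. The sets $\Sigma_n$ and their limit $\Sigma^*$ meet every circle about $0$ of radius less than two. By \eqref{eq:holder} and quasisymmetry of $\gamma_{\wt\theta}$, the maps $\Xi_n$ are uniformly H\"older on $\Sigma_n\cap B(0,1/4)$.

Let $t$ lie in this set, with $s=\Xi_n(t)\in B(0,3/2)$. Lemma~\ref{lem:match} and \eqref{eq:angle} give
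\begin{equation}\label{eq:close}
 N_n(t,z+\xi_{1,n}(t))=\wt N_n(s,z+\wt\xi_{1,n}(s))+O(\eta_n)
\end{equation}
on compact subsets of $\HH$, where $\eta_n$ is a fixed positive power of $r_n$. The doubling condition shows that $U$ is not harmonic on $B(0,2)$. By Lemma~\ref{lem:identity}, applied to a constant map,
\begin{equation}\label{eq:nonconstant}
 \text{the set }\{t:N(t)\sim\wt N(0)\}\text{ does not accumulate at }0.
\end{equation}

\begin{lemma}\label{lem:approx}
For every $D$ there is $\varepsilon>0$ such that every $D$-doubling pair with $\rho<\varepsilon$ admits a holomorphic map $g:B(0,\varepsilon)\to\D$ with
\[
 |\Xi_{q,\rho}-g|\le r^\varepsilon
\]
wherever both maps are defined. Every limit $g$ of such maps as $\rho\to0$ is nonconstant and satisfies $N(t)\sim\wt N(g(t))$ for all $t$. Moreover, $U-\wt U\circ g$ is harmonic.
\end{lemma}

\begin{proof}
The assertions about limits follow from \eqref{eq:close}, \eqref{eq:nonconstant} and Lemma~\ref{lem:identity}. For existence, it suffices to show that every sequence as above has a subsequence for which some $\varepsilon>0$ works.

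\step{Step 1. Remove the translations.}
By \eqref{eq:close}, $N(0,\cdot)=\wt N(0,\cdot)$. Choose a high point $z_*$ with $\partial_zN_1(0,z_*)\ne0$. For $t$ near $0$, let $\zeta_n(t)$ be the small holomorphic solution of
\[
 N_{1,n}(t,z_*+\zeta_n(t))=N_1(0,z_*).
\]
Let $V_n(t)$ be the restriction of $N_n(t,\cdot+\zeta_n(t))$ to a small disk about $z_*$, and define $\wt V_n$ in the same way. These are holomorphic maps into a Banach space, with limits $V$ and $\wt V$. When $t\in\Sigma_n$ is small and $n$ is large, the quantities $s$, $\xi_{1,n}(t)$ and $\wt\xi_{1,n}(s)$ in \eqref{eq:close} are small. Therefore
\begin{equation}\label{eq:V}
 V_n(t)=\wt V_n(\Xi_n(t))+O(\eta_n)\qquad\text{for $t\in\Sigma_n$ near $0$.}
\end{equation}

\step{Step 2. Invert the cubic family.}
We do not know that $\wt V$ is an immersion, so we use the classical construction of a universal denominator. By Lemma~\ref{lem:arc}(iii), the fiber of $\wt V$ through a point of $\wt Z^*$ is a single point. Choose a linear coordinate $\wt V^1$ that is nonconstant, and let $k$ be its local degree at $0$. Take $s_*\in\wt Z^*\setminus\{0\}$ near $0$. Choose a second linear coordinate $\wt V^2$ that separates $s_*$ from the other $k-1$ points of its $\wt V^1$-fiber. From now on we keep only these two coordinates of all our maps.

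For $w_1$ near $\wt V^1(0)$, let $s_1(w_1),\dots,s_k(w_1)$ be the small solutions of $\wt V_n^1(s)=w_1$. Define
\[
 Q_n(w)=\sum_l\prod_{j\ne l}\bigl(w_2-\wt V_n^2(s_j)\bigr),\qquad
 T_n(w)=\sum_ls_l\prod_{j\ne l}\bigl(w_2-\wt V_n^2(s_j)\bigr).
\]
These expressions are symmetric in the roots, so they are holomorphic in $w=(w_1,w_2)$ and converge as $n\to\infty$. They satisfy $T_n(\wt V_n(s))=s\,Q_n(\wt V_n(s))$.

The limit $Q\circ\wt V$ does not vanish at $s_*$, so it has no zeros in a punctured neighborhood of $0$. If $Q\circ V$ vanished identically, \eqref{eq:V} would force every limit of $\Xi_n$ to vanish near $0$. This would contradict \eqref{eq:close} and \eqref{eq:nonconstant}. We can therefore fix a small $\delta$ such that $Q\circ V$ has no zeros in $0<|t|\le2\delta$.

\step{Step 3. Remove the poles.}
Regard $Q_n,T_n,s_l$ as functions of $t$ by composing with $V_n$. On $\Sigma_n\cap B(0,2\delta)$, equation \eqref{eq:V} gives
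\[
 T_n-\Xi_nQ_n=O(\eta_n),\qquad\prod_l(\Xi_n-s_l)=O(\eta_n).
\]
Thus the bounded holomorphic function $\prod_l(T_n-s_lQ_n)$ is $O(\eta_n)$ on this set. By Theorem~\ref{thm:beurling}, it is $O(\eta_n^\beta)$ for $|t|\le\delta$; we may take $\beta<1/2$.

The function $Q_n$ has boundedly many zeros in this disk, and they tend to $0$. Outside the disks of radius $\varrho_n=\eta_n^{\beta/k}$ about them, we have $|Q_n|^k\gtrsim\varrho_n^{kn_0}$, where $n_0\ge1$ bounds their number. Replace $\varrho_n$ by $\varrho_n^{1/n_0}$. Then $|Q_n|^k\gtrsim\eta_n^\beta$ outside these disks, and so $T_n/Q_n$ is bounded there.

Let $g_n$ be the Cauchy integral of $T_n/Q_n$ over $|t|=\delta$. It is bounded on $B(0,\delta/2)$. At distance at least $\sqrt{\varrho_n}$ from the zeros, Cauchy's formula gives $T_n/Q_n-g_n=O(\sqrt{\varrho_n})$. At such points of $\Sigma_n$, the difference $\Xi_n-g_n$ is therefore bounded by a positive power of $\eta_n$. Every other point of $\Sigma_n\cap B(0,\delta/4)$ is within $O(\sqrt{\varrho_n})$ of such a point, by Lemma~\ref{lem:support}. H\"older continuity extends the estimate to these points. Finally $g_n(0)\to0$, so $|g_n|<1$ on a smaller fixed disk.
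\end{proof}

\subsection{Passage to smaller scales}

Call $(q,\rho)$ \emph{good} if it is $D_0$-doubling and the map in Lemma~\ref{lem:approx}, for $D=D_0$, can be chosen with $|g'(0)|\ge1/D_0$. The constant $D_0$ is fixed by the next lemma.

\begin{lemma}\label{lem:propagate}
There is $D_0$ with the following property. Let $(q_n,\rho_n)$ be $D$-doubling for some $D$, with $\rho_n\to0$ and $g_n\to g$. Let $t_n\in\Sigma_n$ tend to $t$, and suppose that $g$ is univalent on $B(t,10\kappa)$. Then the pair $(q_n',\kappa\rho_n)$, where $q_n'=q_n+\rho_nt_n$, is good for large $n$.
\end{lemma}

\begin{proof}
Let $l\in\{1,2\}$. The ratio $M(q_n',l\kappa\rho_n)/r_n$ tends to the uniform distance from $U$ to the harmonic functions on $B(t,l\kappa)$. Since $U-\wt U\circ g$ is harmonic, this equals the corresponding distance for $\wt U$ on $g(B(t,l\kappa))$. By Koebe's theorem, that domain lies between two disks about $g(t)$ with radii comparable to $\ell=\kappa|g'(t)|$. Lemma~\ref{lem:arc}(ii), for the cubic family, gives
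\[
 M(q_n',l\kappa\rho_n)\asymp\diam\hat\alpha\bigl(B(\Xi(q_n'),\ell d_n)\bigr)
\]
for large $n$, with constants independent of $D$ and $\kappa$. Hence the new pairs are doubling with a fixed constant, and their normalizing lengths satisfy $d_n'\asymp\ell d_n$.

A limit of the new approximating maps agrees with
\[
 s\longmapsto\bigl(g(t+\kappa s)-g(t)\bigr)\lim(d_n/d_n')
\]
on a set accumulating at $0$, and hence near $0$. The derivative of this map at $0$ has modulus comparable to one, again with fixed constants.
\end{proof}

\begin{lemma}\label{lem:smooth}
If $(q,\rho)$ is good and $\rho$ is sufficiently small, then $\Xi:Z\to\Gamma_{\wt\theta}$ is a $C^{1+}$-conformal equivalence at $q$.
\end{lemma}

\begin{proof}
The map $g$ of a good pair is univalent on a fixed disk $B(0,20\kappa)$. By Lemma~\ref{lem:propagate} and compactness, if $(q,\rho)$ is good and $\rho$ is small, then $(q',\kappa\rho)$ is good for every $q'\in\Sigma\cap B(q,\kappa\rho)$. By induction, all the pairs $(q',\kappa^n\rho)$ with $n\ge1$ are good.

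For such a pair $(q',\rho')$, estimate \eqref{eq:holder} bounds the error in Lemma~\ref{lem:approx} by a power $\rho'^{\,2\varepsilon}$. On $B(0,\rho'^{\,\varepsilon})$, the map $g$ differs from its linear part by the same order. Consequently there is $\varepsilon'>0$ such that, for every small $s$, some number $\ell(q',s)\ne0$ satisfies
\[
 |\Xi(p)-\Xi(q')-\ell(q',s)(p-q')|\lesssim|\ell(q',s)|\,s^{1+\varepsilon'}\qquad\text{for }p\in\Sigma\cap B(q',s).
\]
By Lemma~\ref{lem:support} there is $p\in\Sigma$ with $|p-q'|=s/2$. Testing the estimate at such points gives
\[
 \frac{\ell(q',s)}{\ell(q',2s)}=1+O(s^{\varepsilon'}),\qquad\frac{\ell(p,s)}{\ell(q',s)}=1+O(s^{\varepsilon'}).
\]
Thus $\Xi$ has a nonzero H\"older continuous complex derivative on $\Sigma$ near $q$, with Taylor remainder $O(|p-q'|^{1+\varepsilon'})$. Whitney's extension theorem gives a local $C^{1+\varepsilon'}$ diffeomorphism $\chi$ that equals $\Xi$ on $\Sigma$ and satisfies $\bar\partial\chi=0$ there.

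It remains to identify $Z$ with the arc $\chi^{-1}(\Gamma_{\wt\theta})$. This arc cuts a small Jordan neighborhood of $q$ into two domains disjoint from $\Sigma$. If one $c_i$ were on the Siegel boundary over both domains, it would be so throughout the neighborhood, contrary to Lemma~\ref{lem:support}. So only $c_1$ is on the boundary over one domain, and only $c_2$ over the other. By continuity, $Z$ is exactly the arc.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:universal}\textup{(b)} and \ref{thm:modular}]
Let $p_0$ be an arc point with admissible angle. By Lemma~\ref{lem:arc}(ii), all pairs $(p_0,\rho)$ with small $\rho$ are doubling with one constant. Take a limit $g$ as in Lemma~\ref{lem:approx}. If $g'(0)=0$, every nonzero $t\in\Sigma^*$ near $0$ has a partner $t'\ne t$ with $g(t')=g(t)$. Then $N(t')\sim N(t)$, contrary to Lemma~\ref{lem:arc}(iii). Hence $g$ is univalent near $0$. Lemmas~\ref{lem:propagate} and~\ref{lem:smooth} show that $\Xi$ is a $C^{1+}$-conformal equivalence at $p_0$.

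For the identity matrix and $b=0$, every angle is admissible. This proves that arc points are regular, and the converse is immediate. Taking the first family to be cubic proves the first assertion of Theorem~\ref{thm:modular}.

Let $J$ be any subarc of $\Gamma_{\wt\theta}$. For $x_0\notin\Lambda_\theta$, we can choose $b$ so that $\gamma_{\wt\theta}(ax_0+b)$ is interior to $J$. Thus, apart from a countable set, $\Gamma_\theta$ is covered by countably many bi-Lipschitz images of subsets of $J$. Hence $\dim_H\Gamma_\theta\le\dim_HJ$, and the reverse inequality follows by symmetry. Numbers with the same tail are equivalent under $GL_2(\Z)$. The case of determinant $-1$ reduces to the preceding one, since $\Gamma_{-\theta}$ is the complex conjugate of $\Gamma_\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}\textup{(a)}]
The regular points clearly form an open subset of $\Sigma$. Let $\mu$ be the Laplacian of $u$. Testing against a bump function gives $\mu(B(q,\rho/2))\lesssim M(q,\rho)$. If no pair $(q,\rho)$ with small $\rho$ is $8$-doubling, then $\mu(B(q,\rho))=O(\rho^3)$. The set of such $q$ has $\mu$-measure zero. Since $\mu$ has support $\Sigma$, a dense set of points $q\in\Sigma$ admit $8$-doubling pairs $(q,\rho_n)$ with $\rho_n\to0$.

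For such a point, the limit $g$ in Lemma~\ref{lem:approx} is nonconstant. As $\Sigma^*$ accumulates at $0$, it contains a small $t$ with $g'(t)\ne0$. Lemmas~\ref{lem:propagate} and~\ref{lem:smooth} now give regular points converging to $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:similar}]
Since $\theta$ is quadratic, there is a matrix as in \eqref{eq:modular} with $\wt\theta=\theta$ and $a<1$. Choose an integer $l\ge1$ with $lx_0\in\Lambda_\theta$. Multiplication by $a$ permutes the finite group $l^{-1}\Lambda_\theta/\Lambda_\theta$. After passing to a power of the matrix, we therefore have $b=(1-a)x_0\in\Lambda_\theta$. Then $ax_0+b=x_0$, so $x_0$ is admissible. The preceding proof of Theorem~\ref{thm:modular} gives $\sigma\ne0$ with
\[
 \gamma_\theta(x_0+ax)-c_0=\sigma\bigl(\gamma_\theta(x_0+x)-c_0\bigr)\bigl(1+O(|x|^\varepsilon)\bigr).
\]
Successive terms of the sequence defining $\gamma_\infty(x)$ have ratio $1+O(|a^nx|^\varepsilon)$. The limit therefore exists locally uniformly, is nonzero for $x\ne0$, and satisfies $\gamma_\infty(ax)=\sigma\gamma_\infty(x)$. Continuity at $0$ forces $|\sigma|<1$. Quasisymmetry of $\gamma_\theta$ implies that of $\gamma_\infty$, and also the Hausdorff convergence of the rescaled curves in the sphere. The last assertion follows from the definition of a regular point.
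\end{proof}

\begin{remark}[The unicritical parameter]
For $x_0=0$, the factor $\sigma$ can be read in the dynamical plane of $P_1$. Put $h^x(z)=H_c(A_1(c)+z)$ with $c=\gamma_\theta(x)$, so that $\gamma_\theta(x)-1=h^x(x)-h^x(0)$. Apply \eqref{eq:taylor} to $h^x(z)$ and $h^{ax}(az)$ at $z=x$. The number $e^{v(0)}$ depends continuously on $x$, by the uniform H\"older bound. Hence
\[
 \sigma=\lim_{z\to0,\ z\in\HH}\frac{h^0(az)-1}{h^0(z)-1}.
\]
Thus the Zakeri curve at $c=1$ and the Siegel disk of $P_1$ at its double critical point have the same scaling factor.
\end{remark}

\end{document}
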